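\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\one}{\mathbf 1}

\begin{document}

\title[Triangulations of cyclic polytopes]{Counting triangulations of
even-dimensional cyclic polytopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, for every fixed $k\geq 2$, the cyclic polytope with $n$
vertices in dimension $2k$ has $\exp((s_k+o(1))n^k/k!)$ triangulations,
where $s_k$ is the entropy of stepped surfaces in $\Z^{k+1}$. In
dimension four the constant is the entropy of lozenge tilings, and the
number of triangulations is $(1.38135\ldots)^{n^2/2+o(n^2)}$. The
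decisive step in that dimension cuts certain bipartite tournaments into
alternation acyclic pieces and counts the pieces by their threshold codes.
\end{abstract}
\maketitle

\section*{Introduction}

The triangulations of a convex polygon are counted by the Catalan
numbers. Their closest relatives in higher dimensions are the
triangulations of the cyclic polytope $C(n,d)$. These are the elements
of the higher Stasheff--Tamari orders~\cite{KV,ER,Rambau}, and for even
$d$ they encode tilting modules of the higher Auslander algebras of type
$A$~\cite{OT}. The problem of finding their number $t(n,d)$ was raised by
Kapranov and Voevodsky~\cite[\S5.2]{KV}. Beyond the polygon, there is a
formula of Azaola and Santos~\cite{AS} for $n=d+4$, and there are
computer enumerations by Rambau and Reiner~\cite{RR} and by Joswig and
Kastner~\cite{JK}, who describe the general question as wide open. For
fixed $d=2k$, a construction of Kalai gives
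$t(n,2k)\geq 2^{\Omega(n^k)}$ (see \cite{Kalai} and
\cite[\S6.1]{DRS}), and Dey's general bound~\cite{Dey} gives
$t(n,2k)\leq 2^{O(n^k\log n)}$.

This paper finds the leading term of $\log t(n,d)$, including its
constant, in every even dimension $d\geq 4$. We prove
(Theorem~\ref{thm:main}) that
$$
\lim_{n\to\infty}\frac{\log t(n,2k)}{n^k/k!}=s_k\qquad(k\geq 2),
$$
where $s_k$ is the entropy of stepped surfaces in $\Z^{k+1}$. For $k=2$
these surfaces are lozenge tilings, and we obtain
$$
\log t(n,4)=\left(\frac{3\sqrt3}{8\pi}\,L(2,\chi_{-3})+o(1)\right)n^2 .
$$
The polygon is a true exception: it has entropy $\log 4$ per vertex,
whereas $s_1=\log 2$.

For the upper bound we cut the vertex set into intervals and sort the
$k$-dimensional faces by the number of intervals they meet. Those meeting
$k+1$ intervals turn out to form pieces of stepped surfaces. The others
carry a negligible amount of information when $k\geq 3$. In dimension
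four they do not. There they define orientations of complete bipartite
graphs, and these are numerous enough to compete with the surfaces. To
count them we use a code resembling one in Hetyei's work on alternation acyclic
tournaments~\cite{Hetyei}: an orientation without alternating cycles is
described by a linear order and a single threshold at each vertex. Our
orientations may have alternating cycles, but they split into pieces that
have none, and the geometry supplies the linear orders. Counting the
thresholds shows that these faces contribute at most $0.322$ each to the
logarithm, just below $s_2=0.3230\ldots$.

Section~\ref{sec:prelim} collects the known results that we need, and
Section~\ref{sec:lower} proves the lower bound. Section~\ref{sec:blocks}
sets up the upper bound. The two main classes of faces are treated in
Sections~\ref{sec:bulk} and~\ref{sec:chords}. Threshold codes on binary
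trees are counted in Section~\ref{sec:trees} and applied to dimension four
in Section~\ref{sec:four}. The main theorem is assembled in
Section~\ref{sec:main}, and Section~\ref{sec:concl} lists some questions
that remain open.

\section{Preliminaries}
\label{sec:prelim}

Throughout, $k\geq2$ is fixed, implied constants depend only on $k$, and
logarithms are natural.

\subsection{Triangulations of cyclic polytopes}

The polytope $C(n,2k)$ is the convex hull of the points
$(v,v^2,\ldots,v^{2k})$ for $v=1,\ldots,n$. We name the vertices by $v$
and picture them around a circle. A triangulation $T$ is regarded as a
simplicial complex. The word \emph{simplex} is reserved for its maximal
faces, and $X=X(T)$ denotes the set of its faces with $k+1$ vertices.

Two $(k+1)$-sets \emph{intertwine} if they are disjoint and their elements
alternate around the circle. A $(k+1)$-set is \emph{separated} if no two
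of its elements are neighbors on the circle. The relative interior of a
separated set lies in the interior of the polytope. Any other $(k+1)$-set
is a face of the polytope, belongs to every $X(T)$, and intertwines
nothing. The next result is from \cite[Section 2]{OT}, where the sets
containing both $1$ and $n$ are also included in the count.

\begin{theorem}[Oppermann and Thomas]
\label{thm:OT}
A family of pairwise non-intertwining separated $(k+1)$-sets has at most
$\binom{n-k-2}{k}$ members. Sending $T$ to the separated members of $X(T)$
is a bijection from the triangulations of $C(n,2k)$ to the families
attaining this bound. Every triangulation has $\binom{n-k-1}{k}$ simplices.
\end{theorem}

In particular, a non-intertwining family of $(k+1)$-sets on $m$ points has
$O(m^k)$ members, and for every $(k+1)$-set $\sigma$,
\begin{equation}
\label{eq:max}
\sigma\in X\quad\Longleftrightarrow\quad
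\text{$\sigma$ intertwines no member of $X$.}
\end{equation}

We use three more standard facts~\cite{Rambau,OT,DRS}. Rotating the circle
permutes the triangulations. Placing a new vertex shows that $t(n,2k)$ is
nondecreasing in $n$. Finally, for $n\geq 2k+2$ we may \emph{contract} two
neighboring vertices: identifying them and discarding the simplices that
contain both yields a triangulation of $C(n-1,2k)$, in which the remaining
simplices stay distinct.

\begin{lemma}
\label{lem:geom}
Let $\sigma\in X$ be separated.
\begin{enumerate}
\item[(a)] If $a<a'$ are successive elements of $\sigma$, then
$\sigma\cup\{u\}$ is a face for some $u$ with $a<u<a'$.
\item[(b)] A face $\rho\supseteq\sigma$ with $2k$ vertices lies in two
simplices, and an odd number of elements of $\rho$ lie between their two
additional vertices.
\end{enumerate}
\end{lemma}
\begin{proof}
Affine functions correspond to polynomials of degree at most $2k$. Since
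$\sigma$ passes through the interior of the polytope, a nonzero affine
function vanishing on $\sigma$ is negative at a vertex of some simplex
containing $\sigma$. For (a), apply this to
$(t-a)(t-a')\prod_{v\in\sigma\setminus\{a,a'\}}(t-v)^2$. For (b), the face
$\rho$ is interior, and the two simplices lie on opposite sides of the
hyperplane given by $\prod_{v\in\rho}(t-v)$.
\end{proof}

\subsection{Stepped surfaces}

Let $e_0,\ldots,e_k$ be the standard basis of $\Z^{k+1}$ and let $\one$ be
their sum. We write $x<y$ if $x_i<y_i$ for \emph{every} $i$. An
\emph{antichain} is a set containing no pair $x<y$. The \emph{diagonals}
$x+\Z\one$ are the fibers of the map
$\pi(x)=(x_1-x_0,\ldots,x_k-x_0)\in\Z^k$. A \emph{stepped surface} is an
antichain that meets every diagonal, necessarily in one point.

Every nonempty finite antichain $Y$ extends to a stepped surface: on each
diagonal, take the highest point that is weakly below some element of $Y$.
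A stepped surface through $x$ contains either $x+e_i$ or $x+e_i-\one$.

Let $F(r)$ be the number of restrictions of stepped surfaces to the
diagonals of the cube $\{0,\ldots,r-1\}^k$, up to translation by multiples
of $\one$. The last observation gives $F(r)\leq 2^{r^k}$ and
$F(R)\leq(2F(r))^{\lceil R/r\rceil^k}$. Therefore the \emph{entropy}
$$
s_k=\lim_{r\to\infty}r^{-k}\log F(r)
$$
exists. It is at least $(\log2)/(k+1)$. Indeed, in the surface formed by
the points with coordinate sum in $\{0,\ldots,k\}$, the points of sum $0$
may be shifted by $\one$ independently.

For $k=2$, stepped surfaces project to the lozenge tilings of the plane,
with one diagonal per lozenge. The entropy of these tilings is classical
\cite{Wannier,CKP,KOS,Kenyon}, and the integral below was evaluated by
Smyth~\cite{Smyth}:
\begin{equation}
\label{eq:s2}
s_2=\int_0^1\!\!\int_0^1\log\left|1+e^{2\pi ix}+e^{2\pi iy}\right|dx\,dy
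=\frac{3\sqrt3}{4\pi}L(2,\chi_{-3})=0.32306\ldots
\end{equation}
Here $L(2,\chi_{-3})=1-2^{-2}+4^{-2}-5^{-2}+\cdots$.

\subsection{Alternation acyclic orientations}
\label{sec:code}

In a directed graph on a set of integers, a cycle is \emph{alternating} if
its arcs go up and down in turn. Hetyei~\cite[Section 3]{Hetyei} describes
a tournament without such cycles by a linear order of the vertices,
compatible with the alternating walks, together with one threshold in this
order for each vertex.

We need a similar code for bipartite graphs. Orient the complete bipartite
graph between two sets $U$ and $V$ lying in disjoint intervals, so that
every directed cycle is alternating. Suppose that $U$ is listed as
$u_1,\ldots,u_\ell$, and that a walk $u_i\to v\to u_j$ occurs only when
$i<j$. Then the orientation is alternation acyclic, and it is determined
by its \emph{threshold code} $p:V\to\{0,\ldots,\ell\}$, where
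$$
u_i\to v\quad\Longleftrightarrow\quad i\leq p(v).
$$

\section{Triangulations arising from stepped surfaces}
\label{sec:lower}

The triangulations in this section correspond to the slices of Iyama and
Oppermann~\cite{IO}, studied in this setting by Williams~\cite{Williams}.
We include a direct argument.

\begin{proposition}
\label{prop:lower}
For $n\geq 2k+2$ we have $t(n,2k)\geq F(n-2k-1)^{1/k!}$.
\end{proposition}
\begin{proof}
Put $\theta(x)=(x_1,\ldots,x_k,x_0+n)$ and let $\Delta$ be the set of
$x\in\Z^{k+1}$ with $\theta x\geq x+2\cdot\one$ in every coordinate. The
map $\theta$ preserves $\Delta$ and the order. Reduction modulo $n$ sends
$\Delta$ onto the separated sets, and its fibers are the orbits of
$\theta$. The images of $x$ and $y$ intertwine exactly when
$x<\theta^jy<\theta x$ for some $j\in\Z$. With $r=n-2k-1$, the set
$\Delta$ is the union of the diagonals in a translate of
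$$
\Sigma=\{\mu\in\Z^k:0\leq\mu_1\leq\cdots\leq\mu_k\leq r-1\},
\qquad |\Sigma|=\binom{n-k-2}{k}.
$$

Let $S$ be a stepped surface. The points of $S\cap\Delta$ have distinct
images, since $x<\theta x$. Their images do not intertwine, since
$x<\theta^jy<\theta x$ gives $x<y$ if $j\leq0$ and $y<x$ if $j\geq1$. By
Theorem~\ref{thm:OT} they define a triangulation.

Suppose that $S$ and $S'$ define the same triangulation and share a point
$x\in\Delta$. Let $y\in S'\cap\Delta$ lie on a neighboring diagonal, so
that the coordinates of $x$ and $y$ differ by at most one. We have
$y=\theta^jz$ for some $z\in S\cap\Delta$. If $j>0$ then $z<x$, and if
$j<0$ then $z>x$. Hence $j=0$ and $y\in S$. As $\Sigma$ is connected,
$S\cap\Delta=S'\cap\Delta$.

Thus stepped surfaces have at most $t(n,2k)$ restrictions to $\Sigma$, up
to translation by multiples of $\one$. The cube $\{0,\ldots,r-1\}^k$ is
covered by the $k!$ images of $\Sigma$ under permutations of the
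coordinates. All of them contain the origin, so $F(r)\leq t(n,2k)^{k!}$.
\end{proof}

\section{Blocks and records}
\label{sec:blocks}

We turn to the upper bound. Let
$$
g=\lfloor n^{1/100}\rfloor,\qquad G=g^6 .
$$
Increasing $n$ by less than $G$, we may assume that $G$ divides $n$. Cut
$\{1,\ldots,n\}$ into intervals of length $G$, called \emph{large blocks},
and cut these into intervals of length $g$, called \emph{small blocks}.

To each triangulation we attach a \emph{record}, which is a list of data
that can be written with $o(n^k)$ bits. We build it in four steps, and
then bound the number of triangulations with a given record. The first
item is the following.

\smallskip\noindent
\textbf{(R1)} The members of $X$ that meet at most $k-1$ large blocks.
\smallskip

There are only $O((n/G)^{k-1}G^{k+1})=o(n^k)$ candidates for these, so one
bit per candidate suffices. The next lemma will show that another item is
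short.

\begin{lemma}
\label{lem:few}
Only $O(n^k/g)$ simplices of $T$ meet more than $k+1$ small blocks.
\end{lemma}
\begin{proof}
Let $m=n/g$. For a set $J$ of small blocks, let $N(J)$ count the simplices
that have at least two vertices in each block of $J$ and at most one
vertex in each other block. Contract every block outside $J$ to a point.
Theorem~\ref{thm:OT} gives
$$
\sum_{J'\subseteq J}N(J')=P\bigl(m+|J|(g-1)\bigr),
\qquad\text{where } P(x)=\binom{x-k-1}{k}.
$$
By inclusion and exclusion, $N(J)$ is a finite difference of order $j=|J|$
and step $g-1$ of a polynomial of degree $k$. As $g\leq m$, we get
$N(J)=O(g^jm^{k-j})$ for $j\leq k$. A simplex meeting at least $k+2$
blocks has two or more vertices in at most $k-1$ of them. The number of
such simplices is therefore
$\sum_{j<k}O(m^jg^jm^{k-j})=O(n^{k-1}m)$.
\end{proof}

\section{Faces meeting $k+1$ large blocks}
\label{sec:bulk}

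A \emph{box} is a product $Q=Q_0\times\cdots\times Q_k$ of small blocks,
listed from left to right, that lie in distinct large blocks. We view the
members of $X$ with one vertex in each $Q_i$ as a set $Y_Q\subseteq Q$.
It is an antichain, because two points $x<y$ of $Q$ intertwine. The box is
\emph{occupied} if $Y_Q\neq\emptyset$.

If two $(k+1)$-sets of blocks intertwine, then so do any faces chosen from
them. Hence there are $O((n/g)^k)$ occupied boxes, and they lie in
$O((n/G)^k)$ products of large blocks.

\begin{definition}
An occupied box $Q$ is \emph{tangled} if, for some $i$, there are vertices
$a_1<a'<a_2$ in $Q_i$ with the following two properties. Some point of
$Y_Q$ has $i$th coordinate $a'$, and some face of $T$ consists of $a_1$,
$a_2$ and one vertex from each of the other blocks of $Q$. The remaining
occupied boxes are \emph{clean}.
\end{definition}

\begin{lemma}
\label{lem:tangled}
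There are $O(n^kg^{4-k}/G)$ tangled boxes.
\end{lemma}
\begin{proof}
Fix the large blocks, the index $i$, and the vertices $a_1<a'<a_2$. There
are $O((n/G)^kGg^2)$ ways to do so, and by rotation we may assume $i=0$.
Encode the small blocks $Q_1,\ldots,Q_k$ by the vector
$q\in\{1,\ldots,G/g\}^k$ of their positions within their large blocks. It
suffices to show that $O((G/g)^{k-2})$ vectors $q$ occur. This follows if
no two of them, $q$ and $q'$, differ by a nonzero arithmetic progression,
for then $q$ is determined by its $k-2$ second differences.

Suppose that they do. After exchanging $q$ and $q'$ if necessary, there is
an index $j$ such that $q_l>q'_l$ for $l<j$ and $q_l<q'_l$ for $l>j$. Take
a face $\{a_1,a_2,y_1,\ldots,y_k\}$ from the first box and a face
$\{a',z_1,\ldots,z_k\}$ from the second. Then
$$
a_1<a'<a_2<z_1<y_1<\cdots<z_{j-1}<y_{j-1}<z_j<y_{j+1}<z_{j+1}<\cdots<y_k<z_k .
$$
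Removing $y_j$ from the first face leaves a member of $X$ that intertwines
the second face, a contradiction.
\end{proof}

Let $Q$ be clean. A vertex of $Q_i$ is \emph{used} if it is the $i$th
coordinate of a point of $Y_Q$. Renumber the used vertices of each $Q_i$
consecutively. In these coordinates $Y_Q$ is still an antichain in
$\Z^{k+1}$, so $\pi$ maps it bijectively to a set $D_Q\subset\Z^k$.

A point $x\in Y_Q$ is \emph{inner} if it is separated and every simplex
containing it lies in $Q_0\cup\cdots\cup Q_k$. Let $R_Q$ be the set of the
other points of $Y_Q$. Only $O(n^k/G)$ sets meeting $k+1$ large blocks
fail to be separated. Together with Lemma~\ref{lem:few}, this gives
\begin{equation}
\label{eq:rim}
\sum_{Q\text{ clean}}|R_Q|=O(n^k/g).
\end{equation}

\begin{lemma}
\label{lem:inner}
If $x$ is an inner point of a clean box $Q$, then all $2k$ neighbors of
$\pi(x)$ in $\Z^k$ belong to $D_Q$.
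\end{lemma}
\begin{proof}
Consider a simplex containing $x$, and a further vertex of it, say in
$Q_i$. Exchanging $x_i$ for this vertex gives a point of $Y_Q$, so the
vertex is used. Since $Q$ is clean, it is $x_i+1$ or $x_i-1$ in the new
numbering, and the simplex does not contain both of these. The simplex has
$k$ further vertices in all. It is therefore described by a vector in
$\{+,-,0\}^{k+1}$ with exactly one zero.

Suppose this vector has the sign $\varepsilon$ in position $j$ and its
zero in position $l$. Remove the vertex $x_j+\varepsilon$ and pass to the
adjacent simplex. The common face has one vertex in each of $Q_j$ and
$Q_l$, and two in every other block. The new vertex must lie in $Q_j$ or
$Q_l$, and by Lemma~\ref{lem:geom}(b) it is $x_j-\varepsilon$ or
$x_l+\varepsilon$. So either the sign in position $j$ is reversed, or it
changes places with the zero.

Now fix $i$ and $\varepsilon$. If some simplex containing $x$ has
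$\varepsilon$ in position $i$, then $x+\varepsilon e_i\in Y_Q$. Suppose
that none does. Then some simplex has its zero in position $i$, because
removing a sign $-\varepsilon$ from that position cannot reverse it. Among
these simplices choose one with the fewest signs $\varepsilon$. Removing
such a sign could not move it to position $i$, so it would be reversed,
contrary to our choice. Thus all signs equal $-\varepsilon$, and
$x+\varepsilon e_i-\varepsilon\one\in Y_Q$. In both cases
$\pi(x+\varepsilon e_i)\in D_Q$.
\end{proof}

\noindent
\textbf{(R2)} The list of occupied boxes, with the tangled ones marked.
For each tangled box, the set $Y_Q$. For each clean box, the used vertices
and the sets $R_Q$ and $D_Q$.
\smallskip

The list takes $O((n/g)^k\log n)$ bits. A tangled box takes $g^{k+1}$ bits,
for a total of $O(n^kg^5/G)$ by Lemma~\ref{lem:tangled}. The used vertices
take $O(g)$ bits per box, and the sets $R_Q$ take $O(n^k(\log n)/g)$ bits
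by (\ref{eq:rim}). By Lemma~\ref{lem:inner}, each component of
$\Z^k\setminus\pi(R_Q)$ is contained in $D_Q$ or disjoint from it. There
are at most $2k|R_Q|+1$ components, and one bit for each determines $D_Q$.
Altogether (R2) takes $o(n^k)$ bits.

\begin{proposition}
\label{prop:bulk}
Fix the record and let $N_1=\sum_{Q\text{ clean}}|D_Q|$. There are at most
$\exp(s_kN_1+o(n^k))$ possibilities for the set of members of $X$ that
meet $k+1$ large blocks.
\end{proposition}
\begin{proof}
Only the clean boxes remain to be described. Tile $\Z^k$ with cubes of
side $r=\lfloor g^{1/(2k)}\rfloor$. By Lemma~\ref{lem:inner}, a cube
meeting $D_Q$ is contained in $D_Q$ or contains a point of $\pi(R_Q)$. So
at most $|D_Q|/r^k+|R_Q|$ cubes meet $D_Q$.

The set $Y_Q$ extends to a stepped surface. Over one cube it is thus
determined by one of $F(r)$ patterns and by one coordinate of one of its
points, which takes at most $g$ values. We have
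$\log(gF(r))=(s_k+o(1))r^k$. Summing over the boxes and using
(\ref{eq:rim}), the logarithm of the number of possibilities is at most
$(s_k+o(1))N_1+O(n^kg^{-1/2})$. Finally, $N_1\leq|X|=O(n^k)$.
\end{proof}

\section{Faces meeting $k$ large blocks}
\label{sec:chords}

A \emph{frame} is a set of $k$ large blocks. A \emph{chord} is a pair
$(a,a')$ of vertices of one large block with $a'\geq a+2$. Two chords
$(a,a')$ and $(x,x')$ \emph{cross} if $a<x<a'<x'$ or $x<a<x'<a'$. A
separated set meeting exactly the blocks of a given frame consists of a
chord in one of them and one vertex in each of the others.

\begin{definition}
A chord is \emph{active} in a frame if it occurs in this way in a member
of $X$. The frame is \emph{good} if no two of its blocks are neighbors on
the circle and no two of its active chords cross. Otherwise it is
\emph{bad}.
\end{definition}

\begin{lemma}
\label{lem:bad}
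With $m=n/G$, there are $O(G^4m^{k-1/2})$ bad frames.
\end{lemma}
\begin{proof}
Let $H=\lfloor\sqrt m\rfloor$. Discard the $O(Hm^{k-1})$ frames having two
blocks at most $H$ places apart on the circle. Fix a large block and two
crossing chords $a<x<a'<x'$ in it, in at most $mG^4$ ways. By rotation we
may assume that this is the first block. Describe the rest of a frame by
the increasing vector $q=(q_2,\ldots,q_k)$ of the positions of its other
blocks.

Suppose both chords are active in the frames $q$ and $q+(h,\ldots,h)$,
where $1\leq h\leq H$. Take a face $\{a,a',v_2,\ldots,v_k\}$ from the
first frame and a face $\{x,x',w_2,\ldots,w_k\}$ from the second. Then
$a<x<a'<x'<v_2<w_2<\cdots<v_k<w_k$, so they intertwine, which is
impossible. Hence both chords are active in only $O(m^{k-1}/H)$ of the
remaining frames.
\end{proof}

Consider a good frame and an active chord in its block $A_i$. Choose
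another block $A_j$ of the frame, and fix one vertex in each of the
remaining $k-2$ blocks. Letting the last vertex run through $A_j$ gives a
\emph{line} of $(k+1)$-sets in direction $j$. Its \emph{range} is the
smallest interval of $A_j$ containing all vertices that yield a member of
$X$. The range may be empty.

\smallskip\noindent
\textbf{(R3)} The list of bad frames, and all members of $X$ that meet
exactly the blocks of a bad frame. For each good frame, the active chords
and the ranges of all lines.
\smallskip

The list takes $m^k$ bits. The bad frames take $O(G^{k+1})$ bits each, for
a total of $O(n^kG^5m^{-1/2})=o(n^k)$. A good frame has $O(G)$ active
chords, since they do not cross. It therefore has $O(G^{k-1})$ lines, and
the good frames take $O(n^k(\log G)/G)$ bits in all.

\begin{lemma}
\label{lem:range}
Let $\sigma\notin X$ lie on a line in direction $j$, and suppose that its
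vertex $v\in A_j$ belongs to the range of this line. Then every member of
$X$ intertwining $\sigma$ has a vertex of $A_j$ on each side of $v$.
\end{lemma}
\begin{proof}
Otherwise we could move $v$ to one end of the range without meeting a
vertex of that member. It would then intertwine another member of $X$.
\end{proof}

\begin{proposition}
\label{prop:k3}
For $k\geq3$, the record determines the members of $X$ that meet exactly
$k$ large blocks.
\end{proposition}
\begin{proof}
We only need to consider a set $\sigma$ formed by an active chord of a
good frame and one vertex from each of the other $k-1\geq2$ blocks. Choose
two of these blocks, $A_j$ and $A_l$. We claim that $\sigma\in X$ if and
only if $\sigma$ lies within the ranges of its lines in directions $j$ and
$l$, and intertwines no face listed in (R1).

These conditions are clearly necessary. Suppose that they hold and
$\sigma\notin X$. By (\ref{eq:max}), some $\tau\in X$ intertwines
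$\sigma$. By Lemma~\ref{lem:range}, $\tau$ has two vertices in $A_j$ and
two in $A_l$. Thus $\tau$ meets at most $k-1$ large blocks and is listed
in (R1), a contradiction.
\end{proof}

\begin{remark}
For $k=2$ no short record can do this. Let $n=2m$ with $m\geq5$. Take all
triangles of a triangulation of the cyclic polytope on the odd vertices.
For each pair $u,v$ of even vertices at circular distance at least $4$,
add one of $\{u-1,u+1,v\}$ and $\{v-1,v+1,u\}$. The resulting family is
non-intertwining and has
$\binom{m-4}{2}+\frac32m(m-3)=\binom{n-4}{2}$ members, all separated. Each
of the $2^{m(m-3)/2}$ choices thus gives a triangulation. Independent
local choices of a similar kind appear in~\cite{NSW}.
\end{remark}

\section{Counting threshold codes on binary trees}
\label{sec:trees}

A \emph{binary tree} is a rooted tree in which each node has at most two
children. We order it so that the root is the largest element. Let
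$\Omega_\Gamma(j)$ be the number of order-preserving maps from a binary
tree $\Gamma$ to a chain with $j$ elements. Put
$$
\delta_1=0.41,\quad\delta_2=0.27,\quad\delta_3=0.21,\quad
\delta_i=0.18\ \ (i\geq4),\qquad f(\ell)=\delta_1+\cdots+\delta_\ell ,
$$
and let $\kappa=0.322$. Note that $\kappa<s_2$ by (\ref{eq:s2}). The case
$\ell=1$ of the next statement counts rooted subtrees, a problem closely
related to the one solved by Sz\'ekely and Wang~\cite{SW}.

\begin{proposition}
\label{prop:omega}
Every binary tree $\Gamma$ satisfies
$\log\Omega_\Gamma(\ell+1)\leq f(\ell)(|\Gamma|+1)$ for all $\ell\geq1$.
\end{proposition}
\begin{proof}
Define $\varphi_0(j)=1$ and
$\varphi_{h+1}(j)=\sum_{i=1}^j\varphi_h(i)^2$, and put
$\rho_h(j)=\varphi_{h+1}(j)/\varphi_h(j)$. We have $\rho_0(j)=j$. The
number $\rho_{h+1}(j)$ is the average of
$\rho_h(1)^2,\ldots,\rho_h(j)^2$ with the weights $\varphi_h(i)^2$. By
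induction, $\rho_h(j)$ is nondecreasing in $j$, and
$\rho_{h+1}(j)\leq\rho_h(j)^2$.

Let $\Phi_j$ be the function on $[1,\infty)$ that equals
$\log\varphi_h(j)$ at $2^h$ and is linear between successive powers of
two. Its slopes $c_h(j)=2^{-h}\log\rho_h(j)$ are nonincreasing in $h$, so
$\Phi_j$ is concave. Since $\varphi_h(j)^2\leq\varphi_{h+1}(j)$, we also
have $\Phi_j(2^h)\leq2^hc_h(j)$. Together these facts give
\begin{equation}
\label{eq:slope}
\Phi_j(w)\leq c_h(j)\,w\qquad\text{for all $w\geq1$ and $h\geq0$.}
\end{equation}

We show by induction that $\log\Omega_\Gamma(j)\leq\Phi_j(w)$, where
$w=|\Gamma|+1$. This holds for the empty tree. Otherwise let $\Gamma_1$
and $\Gamma_2$ be the two subtrees of the root, possibly empty, and let
$w_i=|\Gamma_i|+1$. Then $w=w_1+w_2$, and by concavity
$$
\Omega_\Gamma(j)=\sum_{i=1}^j\Omega_{\Gamma_1}(i)\,\Omega_{\Gamma_2}(i)
\leq\sum_{i=1}^j\exp\bigl(2\Phi_i(w/2)\bigr).
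$$
On each interval $[2^{h+1},2^{h+2}]$, the logarithm of the right-hand side
is a convex function of $w$ that agrees with $\Phi_j$ at both ends. It is
therefore at most $\Phi_j(w)$.

By (\ref{eq:slope}) it remains to find, for each $j=\ell+1$, an $h$ with
$c_h(j)\leq f(j-1)$. For $j\leq8$ this is done in the following table,
where $c_h(j)$ is rounded up.
$$
\begin{array}{c|ccccccc}
j&2&3&4&5&6&7&8\\ \hline
h&3&3&3&3&2&2&2\\
\varphi_h(j)&26&222&1122&4147&91&140&204\\
\varphi_{h+1}(j)&677&49961&1308845&18506454&12428&32028&73644\\
c_h(j)&0.408&0.678&0.883&1.051&1.230&1.359&1.473\\
f(j-1)&0.41&0.68&0.89&1.07&1.25&1.43&1.61
\end{array}
$$
For $j\geq9$ use $c_1(j)=\frac12\log\bigl((j+1)(2j+1)/6\bigr)$. We have
$c_1(9)<1.73<f(8)$, and the derivative of $c_1$ is less than $1/j<0.18$.
\end{proof}

\begin{proposition}
\label{prop:chains}
Every nonempty binary tree $\Gamma$ can be partitioned into chains whose
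sizes $\ell_1,\ell_2,\ldots$ satisfy
$\sum_if(\ell_i)\leq\kappa(|\Gamma|+\frac12)$.
\end{proposition}
\begin{proof}
Give the leaves height $1$, and give any other node height one more than
the largest height of a child. Join each node of height $j\geq2$ to one
child of height $j-1$. This partitions $\Gamma$ into chains. If $S_j$
nodes have height at least $j$, then $S_j-S_{j+1}$ chains have size at
least $j$. Hence
$$
\sum_if(\ell_i)=\sum_j\delta_j(S_j-S_{j+1})
=0.41S_1-0.14S_2-0.06S_3-0.03S_4 .
$$
The nodes of height greater than $j$ form a subtree at the root, possibly
empty, from which at most $S_{j+1}+1$ subtrees hang. Every node of height
$j$ is the root of one of these. So $S_j+1\leq2(S_{j+1}+1)$. With
$w=|\Gamma|+1$ we get $S_1=w-1$ and $S_j\geq2^{1-j}w-1$. The sum is thus at
most $0.32125\,w-0.18\leq\kappa(w-\frac12)$.
\end{proof}

\section{The orientations in dimension four}
\label{sec:four}

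In this section $k=2$. Let $\{A,B\}$ be a good frame. All definitions and
statements also apply with $A$ and $B$ exchanged.

Let $(a,a')$ be an active chord in $A$, with $\{a,a',v\}\in X$ and
$v\in B$. By Lemma~\ref{lem:geom}(a), $\{a,u,a',v\}$ is a face for some
$u$ between $a$ and $a'$. Each of $(a,u)$ and $(u,a')$ is then an active
chord or a pair of neighbors. The vertex $u$ depends only on the chord,
since two candidates $u<u'$ would give the crossing active chords $(a,u')$
and $(u,a')$. We call $u$ the \emph{apex} of the chord.

The active chords passing over a given vertex are nested, and a chord over
$u$ nested inside $(a,a')$ would cross $(a,u)$ or $(u,a')$. So a vertex is
the apex of at most one active chord, which we denote by $(u^-,u^+)$.
Write $x\preceq u$ if $u^-<x<u^+$. Splitting chords repeatedly shows that
these vertices $x$ are apexes and form a binary tree with root $u$.

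For an apex $u\in A$ and a vertex $v\in B$, draw an arc
$$
u\to v\quad\text{if}\quad\{u^-,u^+,v\}\in X .
$$
The arcs in the two directions correspond bijectively to the separated
members of $X$ that meet exactly $A$ and $B$. Let $I(u)\subseteq B$ be the
range of the only line belonging to $(u^-,u^+)$. If $u$ is not an apex,
let $I(u)$ be empty.

\begin{lemma}
\label{lem:arcs}
Let $u\in A$ be an apex and let $v\in B$.
\begin{enumerate}
\item[(a)] If $u\to v$ and $x\preceq u$, then $x\to v$.
\item[(b)] If $v\to x$ for some $x\preceq u$, then $u\not\to v$. The
converse holds when $v\in I(u)$.
\item[(c)] If $v\in I(u)$ and $u\in I(v)$, then exactly one of $u\to v$
and $v\to u$ holds.
\end{enumerate}
\end{lemma}
\begin{proof}
If $u\to v$, then $\{u^-,u,u^+,v\}$ is a face. This gives (a) for the
children of $u$, and hence in general.

The first claim of (b) holds because $\{x,v^-,v^+\}$ intertwines
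$\{u^-,u^+,v\}$. Conversely, let $v\in I(u)$ and $u\not\to v$. By
(\ref{eq:max}) and Lemma~\ref{lem:range}, there is a face $\{x,y,z\}$ with
$u^-<x<u^+$ and with $y<v<z$ in $B$. The apex $w$ of $(y,z)$ satisfies
$w\to x$ and $v\preceq w$, so $v\to x$ by (a).

In (c), the two arcs exclude each other by (b). If both are absent, then
(b) gives $v\to x$ and $u\to y$ for some $x\preceq u$ and $y\preceq v$.
Then $y\to x$ by (a), and this contradicts $u\to y$ by (b).
\end{proof}

A \emph{window} is a pair of small blocks $A'\subset A$ and $B'\subset B$.
It is \emph{plain} if no $I(u)$ with $u\in A'$ has an endpoint in $B'$,
and no $I(v)$ with $v\in B'$ has an endpoint in $A'$. At most $4G$ windows
of a good frame are not plain.

In a plain window, each $I(u)$ with $u\in A'$ contains $B'$ or is disjoint
from it. In the first case $u$ is \emph{live}. An apex $u\in A'$ is
\emph{short} if all $x\preceq u$ lie in $A'$, and \emph{long} otherwise.
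The chord of a long apex passes over one of the two vertices adjacent to
$A'$, so the long apexes can be covered by two chains. By
Lemma~\ref{lem:arcs}(a), the arcs from a chain to a vertex of $B'$ are
given by a single threshold.

\smallskip\noindent
\textbf{(R4)} For each window that is not plain, all of its arcs. For each
plain window, its arcs that start at long apexes.
\smallskip

The first part takes $O((n/G)^2Gg^2)$ bits. The second takes $O(g\log g)$
bits per window. Both totals are $o(n^2)$.

For a plain window $W$, let $U\subseteq A'$ and $V\subseteq B'$ be the sets
of live short apexes. They are determined by (R3), and they are closed
downwards by Lemma~\ref{lem:arcs}(a). Put
$$
\nu(W)=g^2-(g-|U|)(g-|V|).
$$

\begin{proposition}
\label{prop:window}
A plain window $W$ contains at least $\nu(W)$ arcs. Given the record, there
are at most $\exp(\kappa\,\nu(W)+O(g))$ possibilities for its set of arcs.
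\end{proposition}
\begin{proof}
Let $u\in U$ and $v\in B'$. If $v$ is live, then $u$ and $v$ are joined by
an arc, by Lemma~\ref{lem:arcs}(c). If not, then $v$ sends no arc into
$A'$, and $u\to v$ by Lemma~\ref{lem:arcs}(b). The same holds with the two
sides exchanged. Every pair with $u\in U$ or $v\in V$ thus carries an arc,
which proves the first claim.

Next, the arcs from $U$ to $V$ determine all the others. A vertex outside
$U\cup V$ is long or is not live, so the arcs leaving it within $W$ are
known from the record. By Lemma~\ref{lem:arcs}(b), the arcs from $U$ to
$B'\setminus V$ are determined by the arcs leaving $B'\setminus V$. Now
all arcs from $A'$ to $B'$ are known, and the same lemma determines those
from $V$ to $A'$.

Partition each tree of the forest $U$ into chains as in
Proposition~\ref{prop:chains}, and consider one chain
$u_1\prec\cdots\prec u_\ell$. By Lemma~\ref{lem:arcs}(c) the arcs between
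this chain and $V$ orient a complete bipartite graph. By
Lemma~\ref{lem:arcs}(b), a walk $u_i\to v\to u_j$ forces $i<j$. So this
orientation is alternation acyclic, and it has a threshold code
$p:V\to\{0,\ldots,\ell\}$ as in Section~\ref{sec:code}. The code is
order-preserving. Indeed, if $y\preceq v$ and $v\to u_i$, then $y\to u_i$
by Lemma~\ref{lem:arcs}(a), so $p(y)\leq p(v)$.

Let $\alpha=|U|$ and $\beta=|V|$, and let $r_U$ and $r_V$ be the numbers
of trees in $U$ and $V$. By Proposition~\ref{prop:omega}, our chain has at
most $\exp(f(\ell)(\beta+r_V))$ codes. Multiplying over the chains, the
logarithm of the number of possibilities is at most
\begin{equation}
\label{eq:window}
\kappa\,(\alpha+r_U/2)(\beta+r_V).
\end{equation}

If $u$ is a root of $U$, then $u^+\notin U$, since an active chord over
$u^+$ also passes over $u$. These vertices $u^+$ are distinct, and all but
at most one lie in $A'$. Hence $\alpha+r_U\leq g+1$. Similarly
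$\beta+r_V\leq g+1$, and of course $r_V\leq\beta$. Therefore
(\ref{eq:window}) is at most
$\frac\kappa2(g+\alpha)\min(2\beta,g)+O(g)$. Finally,
$$
\tfrac12(g+\alpha)\min(2\beta,g)\leq g^2-(g-\alpha)(g-\beta),
$$
because both sides are linear in $\alpha$ and the inequality holds for
$\alpha=0$ and for $\alpha=g$.
\end{proof}

\section{The asymptotic formula}
\label{sec:main}

\begin{theorem}
\label{thm:main}
For every fixed $k\geq2$, the number of triangulations of $C(n,2k)$
satisfies
$$
\log t(n,2k)=(s_k+o(1))\,\frac{n^k}{k!}.
$$
In particular,
$$
t(n,4)=\exp\left(\frac{3\sqrt3}{8\pi}L(2,\chi_{-3})\,n^2+o(n^2)\right)
=(1.38135\ldots)^{n^2/2+o(n^2)}.
$$
\end{theorem}
\begin{proof}
The lower bound follows from Proposition~\ref{prop:lower} and the
definition of $s_k$.

For the upper bound, the record consists of (R1), (R2), (R3) and, when
$k=2$, (R4). It takes $\exp(o(n^k))$ values. Fix a record that belongs to
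at least one triangulation. For $k=2$, let $N_2$ be the sum of $\nu(W)$
over the plain windows of all good frames. For $k\geq3$, let $N_2=0$. A
triangulation is determined by $X$, and there are $O(n^2/g^2)$ windows.
Propositions~\ref{prop:bulk}, \ref{prop:k3} and~\ref{prop:window}
therefore show that at most
$$
\exp\bigl(s_kN_1+\kappa N_2+o(n^k)\bigr)
$$
triangulations have this record.

Each of these triangulations has at least $N_1-O(n^k/G)$ separated members
of $X$ meeting $k+1$ large blocks. It also has at least $N_2$ separated
members meeting exactly $k$ large blocks. By Theorem~\ref{thm:OT},
$$
N_1+N_2\leq\binom{n-k-2}{k}+o(n^k).
$$
Since $\kappa<s_2$, and $N_2=0$ for $k\geq3$, the exponent above is at most
$s_kn^k/k!+o(n^k)$. Summing over the records completes the proof of the
first formula. The second follows from (\ref{eq:s2}).
\end{proof}

\section{Concluding remarks}
\label{sec:concl}

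We do not know a closed form for $s_k$ when $k\geq3$.
Theorem~\ref{thm:main} reduces the growth of $t(n,2k)$ to this constant of
a lattice model with local constraints. By~\cite{OT}, it also gives the
growth of the number of basic tilting modules of the higher Auslander
algebra $A_n^k$ that lie in its cluster tilting subcategory.

Our error term is certainly far from the truth. In the data of Joswig and
Kastner~\cite{JK}, the second differences of $\log t(n,4)$ at $n=10$, $11$
and $12$ are about $0.392$, $0.374$ and $0.359$. If this sequence
converges, then Theorem~\ref{thm:main} shows that its limit is $s_2$. It
would be interesting to decide whether $\log t(n,4)=s_2n^2/2+O(n)$.

The proof does not cover odd dimensions. There the number of simplices
varies from one triangulation to another, so the faces cannot be shared
out as in Section~\ref{sec:main}. Alternation acyclic tournaments may still
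be relevant. Froese and Renken~\cite{FR1,FR2} identified the
triangulations of $C(n+2,3)$ with a subclass of the terrain-like graphs on
$n$ vertices. They also showed that the terrain-like graphs are counted by
the median Genocchi numbers, the same numbers that count Hetyei's
tournaments.

\end{document}
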